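# A 3.07-Approximation for Capacitated Facility Location by LP Rounding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 3.07-approximation for metric facility location with arbitrary hard capacities and arbitrary opening costs. The best previous ratio was $5+\varepsilon$. Our guarantee is relative to the multi-commodity flow relaxation of An, Singh and Svensson, strengthened by classical submodular inequalities. For their relaxation without any strengthening, we reduce the bound on the integrality gap from 9.0927 to 4.31, also in polynomial time.

## 1. Introduction

An instance of *capacitated facility location* (CFL) has facilities $\mathcal F$, clients $\mathcal D$, and a metric $c$ on $\mathcal F\cup\mathcal D$. Facility $i$ has opening cost $o_i\ge0$ and integer capacity $U_i$. We must open a set of facilities and assign every client to an open facility, with at most $U_i$ clients assigned to $i$. The goal is to minimize the opening costs plus the assignment distances. We assume $\sum_iU_i\ge|\mathcal D|$.

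### Previous results

An, Singh and Svensson [3] introduced the relaxation MFN-LP, the first for CFL with constant integrality gap, and rounded it within a factor of 288. They noted a lower bound of 2 on its gap, and asked whether it can give a ratio below 5. Kao [12] improved 288 to $(10+\sqrt{67})/2\approx9.0927$, the best previous LP-based bound.

The best previous ratio by any method is $5+\varepsilon$, from the local search of Bansal, Garg and Gupta [4]. The recent paper [8] lists both bounds as the best known. Local search gives $3+\varepsilon$ in two special cases: uniform capacities [2] and uniform opening costs [8].

### New results

Let MFN-LP⁺ be MFN-LP together with the inequalities (1) below.

**Theorem 1.** There is a deterministic polynomial-time algorithm for CFL whose solution costs at most $3.07$ times the optimum of MFN-LP⁺. In particular, it is a $3.07$-approximation.

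**Theorem 2.** There is a deterministic polynomial-time algorithm for CFL whose solution costs at most $4.31$ times the optimum of MFN-LP. In particular, MFN-LP has integrality gap at most $4.31$.

Theorem 2 answers the question of [3] about ratios below 5. We do not determine the exact integrality gap, and we do not improve the ratio $3+\varepsilon$ in the two uniform special cases.

### Method and credit

Section 3 uses MFN-LP to reduce to a residual instance in which all undecided facilities have small fractional values. The maximum-matching step there is from [3]. We add two observations: re-optimizing the partial assignment bounds the backward length of every flow path, and backward arcs can be used up to twice their capacity at no extra cost.

Section 4 is the main new part. It rounds the residual instance, losing a factor of only 2 in opening cost. Rerouting load proportionally through shared clients appears in Kao's work [12], which builds on [1]. Our random steps preserve marginals, in the spirit of dependent rounding [9] and the iterative rounding of Byrka et al. [5]. The new ingredients are an exactly balanced capacitated step, and capacity reservations whose expected use is at most one half.

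Section 5 applies greedy augmentation [7, 11]. Section 6 replaces that step by sampling, so that only MFN-LP is needed. Section 7 uses the round-or-cut method of Carr et al. [6], as in [3].

## 2. The relaxations

For a matrix $z$ indexed by $\mathcal F\times\mathcal D$, write $z(i)=\sum_jz_{ij}$, $z(j)=\sum_iz_{ij}$ and $c(z)=\sum_{i,j}c_{ij}z_{ij}$.

For $S\subseteq\mathcal F$, let $o(S)=\sum_{i\in S}o_i$, and let $\operatorname{asg}(S)$ be the minimum cost of assigning all clients to $S$ within the capacities ($\infty$ if this is impossible). By integrality of minimum-cost flow, fractional assignments give the same minimum. Put $\operatorname{cost}(S)=o(S)+\operatorname{asg}(S)$.

A *point* is a rational pair $(x,y)\in[0,1]^{\mathcal F\times\mathcal D}\times[0,1]^{\mathcal F}$. Throughout,
$$F=\sum_io_iy_i,\qquad C=c(x).$$
Both relaxations minimize $F+C$.

### MFN-LP

A matrix $g\ge0$ is *valid* if $g(j)\le1$ for all clients and $g(i)\le U_i$ for all facilities.

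A *route* from client $j_1$ to facility $i_r$ is a simple path $(j_1,i_1,j_2,i_2,\dots,j_r,i_r)$ that alternates between clients and facilities. Its client-to-facility arcs are *forward*, and its other arcs are *backward*.

In path form, the system $\mathrm{MFN}(g,x,y)$ of [3] asks for weights $w_P\ge0$ on routes such that:

- **(M1)** The routes starting at $j$ have total weight $d_j:=1-g(j)$.
- **(M2)** Each forward arc $(j,i)$ carries weight at most $x_{ij}$, and each backward arc $(i,j)$ carries weight at most $g_{ij}$.
- **(M3)** The routes ending at $i$ have total weight at most $y_i(U_i-g(i))$.
- **(M4)** The routes from $j$ to $i$ have total weight at most $y_id_j$.

MFN-LP requires this system to be feasible for every valid $g$.

**Fact A** ([3, Section 2]). MFN-LP is a relaxation of CFL. Given a point and a valid $g$ for which $\mathrm{MFN}(g,x,y)$ is infeasible, one can find in polynomial time an inequality that is valid for MFN-LP and violated by the point. Its bit length is polynomial in the size of the instance.

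If the system is feasible, linear programming and path decomposition give, in polynomial time, a solution with polynomially many routes.

### MFN-LP⁺

For $S$ with $\operatorname{asg}(S)<\infty$, let $\gamma_i(S)=\operatorname{asg}(S)-\operatorname{asg}(S\cup\{i\})\ge0$. For every such $S$, MFN-LP⁺ has the additional constraint
$$\operatorname{asg}(S)-c(x)\le\sum_iy_i\gamma_i(S).\tag{1}$$
These are submodular inequalities of the type introduced by Nemhauser and Wolsey [13]. For completeness, we check that every integral solution $(x,y)$ satisfies them.

Split each facility $i$ into $U_i$ unit slots. View an optimal assignment to $S$ and the assignment $x$ as matchings $M$ and $M^*$ between clients and slots. Both cover all clients. So their symmetric difference consists of disjoint alternating cycles and paths, and each path joins a slot used only by $M$ to a slot used only by $M^*$. In particular, each component contains at most one slot of a facility outside $S$.

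For $i\notin S$, switching $M$ on all components that contain a slot of $i$ gives an assignment to $S\cup\{i\}$. This saves at most $\gamma_i(S)$, and such components exist only if $y_i=1$. Switching any other component gives an assignment to $S$, so it saves at most 0. Switching all components saves $\operatorname{asg}(S)-c(x)$, which proves (1).

## 3. The residual instance

The residual instance is described by two nonnegative matrices $h$ and $\ell$ on $\mathcal F\times\mathcal D$. Client $j$ has demand $h(j)$. It may move up to $2h_{kj}$ units to the location of facility $k$, at price $\ell_{kj}$ per unit.

Formally, a *plan* for $(h,\ell)$ consists of amounts $t_{jki}\ge0$, sent from $j$ to $i$ *via* $k$, and amounts $t_{ji}\ge0$, sent from $j$ to $i$ *directly*, such that
$$\sum_{k,i}t_{jki}+\sum_it_{ji}=h(j)\quad\text{for all }j,\qquad\sum_it_{jki}\le2h_{kj}\quad\text{for all }j,k.$$
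The *load* of $i$ is the total amount sent to $i$. The cost of the plan is
$$\sum_{j,k,i}t_{jki}(\ell_{kj}+c_{ki})+\sum_{j,i}t_{ji}c_{ij}.$$

**Lemma 3.** Given a point $(x,y)$ and a set $A\subseteq\mathcal F$, one can find in polynomial time either a violated inequality as in Fact A, or a valid $g$ supported on $A$ and matrices $h,\ell\ge0$ with the following properties.

- **(a)** For $i\in A$: $2h(i)\le U_i-g(i)$.
- **(b)** For $i\notin A$: $h(i)\le y_iU_i$, and $h_{ij}\le y_ih(j)$ for all $j$.
- **(c)** $c_{ij}\le2\ell_{ij}$ for all $i,j$, and $\sum_{i,j}h_{ij}\ell_{ij}\le C$.
- **(d)** Let $S\supseteq A$. If a plan has load at most $U_i-g(i)$ on each $i\in S$ and no load elsewhere, then $\operatorname{asg}(S)\le2C+\operatorname{cost}(\text{plan})$.

*Proof.* **The partial assignment.** Let $z$ maximize $\sum z_{ij}$ among valid matrices that are supported on $A$ and satisfy $z\le2x$. Form the residual graph on $\mathcal D\cup A$. It has an arc $(j,i)$ if $z_{ij}<2x_{ij}$, and an arc $(i,j)$ if $z_{ij}>0$.

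Let $D'$ and $A'$ be the clients and facilities reachable from $\{j:z(j)<1\}$, including that set itself. Maximality of $z$ gives $z(i)=U_i$ for $i\in A'$. Since no arc leaves $D'\cup A'$,
$$z_{ij}=0\quad(i\in A',\ j\notin D'),\qquad z_{ij}=2x_{ij}\quad(i\in A\setminus A',\ j\in D').\tag{2}$$

Define $g$ as follows.

- For $j\notin D'$, put $g_{ij}=z_{ij}$.
- On $A'\times D'$, let $g$ be a nonnegative matrix of *minimum cost* subject to $g(i)=U_i$ for $i\in A'$ and $g(j)\le1$ for $j\in D'$.
- All other entries are zero.

By (2), the restriction of $z$ is feasible for this minimization. Hence $g$ is valid and
$$c(g)\le c(z)\le2C.$$
Also $d_j=1-g(j)=0$ for $j\notin D'$.

**The routes.** If $\mathrm{MFN}(g,x,y)$ is infeasible, apply Fact A. Otherwise take a solution and keep the routes of positive weight. They start in $D'$, and by (M3) none ends in $A'$.

Truncate each route at its first facility outside $A'$. Backward arcs of positive capacity from $A'$ lead only to $D'$. So all vertices of a truncated route, except the last, lie in $D'\cup A'$. Conditions (M1) and (M2) still hold.

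Let $f_P$ and $b_P$ be the total lengths of the forward and backward arcs of a truncated route $P$. Define
$$h_{ij}=\sum_{P:\,j\to i}w_P,\qquad\ell_{ij}=\frac1{h_{ij}}\sum_{P:\,j\to i}w_Pf_P,$$
with $\ell_{ij}=c_{ij}$ if $h_{ij}=0$. Then $h(j)=d_j$.

**Proof of (a).** For $i\in A'$ we have $h(i)=0$. A truncated route ending at $i\in A\setminus A'$ enters $i$ from $D'$. By (M2) and (2),
$$2h(i)\le\sum_{j\in D'}2x_{ij}=\sum_{j\in D'}z_{ij}\le U_i-g(i).$$

**Proof of (b).** No backward arc of positive capacity leaves a facility $i\notin A$. So every truncated route ending at $i$ already ended there before truncation. Now apply (M3) and (M4).

**Proof of (c).** Condition (M2) gives $\sum h_{ij}\ell_{ij}=\sum_Pw_Pf_P\le C$.

We claim that $b_P\le f_P$ for every truncated route $P=(j_1,i_1,\dots,j_r,i_r)$. This is trivial if $r=1$. Otherwise, increase $g$ by a small $\delta>0$ on all forward arcs of $P$ except the last, and decrease it by $\delta$ on all backward arcs.

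This preserves every $g(i)$, raises $g(j_1)$ by $\delta$, lowers $g(j_r)$ by $\delta$, and preserves every other $g(j)$. We have $g(j_1)<1$, and $g$ is positive on the backward arcs. So the new matrix is feasible for the minimization on $A'\times D'$. The cost changes by at most $\delta(f_P-b_P)$, and the claim follows from optimality.

The triangle inequality now gives $c_{ij}\le f_P+b_P\le2f_P$ for every truncated route from $j$ to $i$. Averaging gives $c_{ij}\le2\ell_{ij}$.

**Proof of (d).** Build a single-commodity flow on $\mathcal F\cup\mathcal D$ from three parts.

- Send $g_{ij}$ along each arc $(j,i)$.
- Send each direct amount $t_{ji}$ along $(j,i)$.
- Send each amount $t_{jki}$ along the truncated routes from $j$ to $k$, in proportion to their weights, and then from $k$ to $i$.

Each client has net outflow 1. Each facility $i$ has net inflow $g(i)$ plus its load.

A route $P$ carries at most $2w_P$. By (M2), the total flow $\beta_{ij}$ on a backward arc $(i,j)$ is therefore at most $2g_{ij}$. Cancel it against the opposite flow $g_{ij}$. What remains has magnitude $|g_{ij}-\beta_{ij}|\le g_{ij}$, so the resulting flow costs at most $c(g)+\operatorname{cost}(\text{plan})$.

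Decompose this flow into paths and cycles, discard the cycles, and shortcut the paths. The result is a feasible fractional assignment to $S$ of no greater cost. ∎

## 4. Rounding the residual instance

In the next lemma, $R$ is a set of facilities that are already open.

**Lemma 4.** Let $R\subseteq\mathcal F$, and let $h,\ell\ge0$ satisfy $c_{ij}\le2\ell_{ij}$ for all $i,j$. Write $d_j=h(j)$. Suppose that every $i\notin R$ has a value $y_i\in[0,\frac12)$ with
$$h(i)\le y_iU_i,\qquad h_{ij}\le y_id_j\quad\text{for all }j.$$
Given rational $\omega\in(0,1]$ and $\varepsilon>0$, one can find in deterministic polynomial time a set $S\supseteq R$ and a plan with these properties. The load is at most $2h(i)$ for $i\in R$, at most $U_i$ for $i\in S\setminus R$, and zero elsewhere. Moreover,
$$o(S\setminus R)+\omega\operatorname{cost}(\text{plan})\le2\sum_{i\notin R}o_iy_i+\omega\Big(\sum_{i\in R,\,j}h_{ij}\ell_{ij}+5\sum_{i\notin R,\,j}h_{ij}\ell_{ij}\Big)+\varepsilon.\tag{3}$$

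We describe a random process, analyze it with a potential function, and then derandomize it.

### 4.1 The state

Ignore clients with $d_j=0$ and facilities $i\notin R$ with $y_i=0$, since their entries of $h$ vanish. For $i\notin R$, put $v_{ij}=h_{ij}/y_i$. Then
$$v_{ij}\le d_j,\qquad\sum_jv_{ij}\le U_i.\tag{4}$$

Initially $S=R$. Each facility $k\notin R$ has a *mass* $p_k$, initially $2y_k<1$. Masses never increase. A facility is *undecided* while its mass is positive. For each client define
$$M_j=\sum_{k\notin R}p_kv_{kj},\qquad m_j=M_j/d_j,\qquad L_j=\sum_{k\notin R}p_kv_{kj}\ell_{kj}.$$
Client $j$ is *active* if $m_j>1$, and *inactive* otherwise. An inactive client stays inactive.

Active clients collect *reservations*. A unit reserved by $j$ at $i$ via $k$ is an option to send one unit that way, at price $\ell_{kj}+c_{ki}$. Let $B_j$ be the total amount reserved by $j$, and let $K_j$ be its total price. Initially every client $j$ reserves $2h_{kj}$ units at $k$ via $k$, for each $k\in R$. Thus, initially,
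$$B_j+M_j=2d_j.\tag{5}$$

Inactive clients send demand directly. Let $u_j$ be the fraction of $d_j$ not yet sent directly, and let $Q_j$ be the cost of what has been sent. Initially $u_j=1$ and $Q_j=0$.

### 4.2 One step

A step opens at most one undecided facility $i$. It also chooses numbers $\Delta_k\in[0,p_k]$, with $\Delta_i=p_i$ for the opened facility. It has the following effects, where "active" refers to the start of the step.

1. Each mass $p_k$ decreases by $\Delta_k$.
2. Each active client $j$ reserves $\Delta_kv_{kj}$ units at $i$ via $k$, for every $k$.
3. Each inactive client $j$ sends $u_jv_{ij}$ units directly to $i$. Thus $u_j$ is multiplied by $1-v_{ij}/d_j$.

If no facility is opened, only the first effect occurs.

For undecided $k$, put $V_k=\sum_{j\text{ active}}v_{kj}$. There are two cases.

**Case 1: some undecided $k$ has $V_k=0$.** Put $\Delta_k=p_k$, and set all other entries of $\Delta$ to zero. Open $k$ with probability $p_k$, and otherwise open nothing. Active clients are unaffected.

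**Case 2: every undecided $k$ has $V_k>0$.** For undecided $i$ and $k$, define
$$a_{ik}=\frac1{V_k}\sum_{j\text{ active}}\frac{v_{kj}v_{ij}}{M_j}.$$
For active $j$ we have $v_{ij}\le d_j<M_j$. Together with the definition of $M_j$, this gives
$$0\le a_{ik}\le1,\qquad\sum_ip_ia_{ik}=1,\qquad\sum_kp_kV_ka_{ik}=V_i.\tag{6}$$
Put
$$s_i=\frac{1-p_i}{1-p_ia_{ii}}\in(0,1],\qquad Z=\sum_i\frac{p_i}{s_i},\qquad\pi_i=\frac{p_i}{s_iZ}.$$
Open one facility $i$, drawn with probability $\pi_i$, and put
$$\Delta_k=s_ip_ka_{ik}+(1-s_i)\mathbf 1[k=i].$$
For $k\ne i$ this lies in $[0,p_k]$. For $k=i$ it equals $1-s_i(1-p_ia_{ii})=p_i$, as required.

**Claim.** Conditional on the current state, every step has the following properties.

- **(P1)** $\mathbb E\Delta_k=\Pr[k\text{ is opened in this step}]$ for every $k$.
- **(P2)** The total amount reserved at the opened facility $i$ is $\sum_k\Delta_kV_k=V_i$.
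- **(P3)** Let $\Lambda=\sum_{j\text{ active}}\sum_k\Delta_kv_{kj}\ell_{kj}$. Then $\mathbb E\sum_k\Delta_kV_kc_{ki}\le4\,\mathbb E\Lambda$.

*Proof.* In Case 1, (P1) holds by construction, and all quantities in (P2) and (P3) are zero. Consider Case 2. By (6),
$$\mathbb E\Delta_k=\frac{p_k}Z\sum_ip_ia_{ik}+\pi_k(1-s_k)=\pi_ks_k+\pi_k(1-s_k)=\pi_k,$$
and
$$\sum_k\Delta_kV_k=s_iV_i+(1-s_i)V_i=V_i.$$
For (P3), use $c_{ii}=0$ and $c_{ki}\le c_{kj}+c_{ij}$:
$$\mathbb E\sum_k\Delta_kV_kc_{ki}=\frac1Z\sum_{j\text{ active}}\sum_{i,k}\frac{(p_iv_{ij})(p_kv_{kj})}{M_j}\,c_{ki}\le\frac2Z\sum_{j\text{ active}}\sum_kp_kv_{kj}c_{kj}.$$
Finally, $p_k/Z\le\pi_k=\mathbb E\Delta_k$ and $c_{kj}\le2\ell_{kj}$. ∎

### 4.3 The final plan

Each step makes at least one more mass zero. After at most $|\mathcal F|$ steps, all masses are zero and all clients are inactive.

Equation (5) is preserved by every step that starts with $j$ active. So at the first moment when $j$ is inactive,
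$$B_j=(2-m_j)d_j\ge d_j.\tag{7}$$
Its reservations never change afterwards.

At the end, $j$ has sent $(1-u_j)d_j$ units directly. It sends the rest by using the fraction $u_jd_j/B_j\le1$ of each of its reservations.

This is a plan, because $j$ reserves at most $2h_{kj}$ via each $k$. For $k\in R$ this holds by definition. For $k\notin R$, the decrements $\Delta_k$ sum to $2y_k$, and $2y_kv_{kj}=2h_{kj}$.

A facility $i\in R$ has load at most $2h(i)$. A facility $i\notin R$ receives reservations and direct amounts only in the step that opens it. By (P2) and (4), their total is at most
$$\sum_{j\text{ active}}v_{ij}+\sum_{j\text{ inactive}}v_{ij}\le U_i.$$
So the load bounds hold for every outcome of the process.

### 4.4 The potential

Define
$$\Phi_j=\begin{cases}\frac12(K_j+5L_j)&\text{if }j\text{ is active},\\[2mm]Q_j+2L_j+\dfrac{d_jK_j}{B_j}\cdot\dfrac{u_j}{1+m_j}&\text{if }j\text{ is inactive},\end{cases}$$
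and
$$\Phi=o(S\setminus R)+\sum_{k\notin R}o_kp_k+\omega\sum_j\Phi_j.$$

**Switching formulas does not increase $\Phi_j$.** When $j$ is first inactive, $Q_j=0$ and $u_j=1$. By (7), the second formula equals
$$2L_j+\frac{K_j}{(2-m_j)(1+m_j)}.$$
This is at most the first formula, because $(2-m)(1+m)=2+m(1-m)\ge2$ for $m\in[0,1]$.

**Initial and final values.** Initially $K_j=2\sum_{i\in R}h_{ij}\ell_{ij}$ and $L_j=2\sum_{i\notin R}h_{ij}\ell_{ij}$. The preceding comparison also covers clients that start inactive. So the initial value of $\Phi$ is at most the right side of (3) without $\varepsilon$.

At the end $m_j=L_j=0$, and $\Phi_j$ is exactly the cost of $j$ in the plan. So the final value of $\Phi$ is the left side of (3).

**A step does not increase $\Phi$ in expectation.** Evaluate each $\Phi_j$ by the formula that applied at the start of the step. We treat three parts of $\Phi$ separately.

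*Facilities.* By (P1), the expectation of $o(S\setminus R)+\sum_ko_kp_k$ is unchanged.

*Active clients.* The sum of their $L_j$ decreases by $\Lambda$. The sum of their $K_j$ increases by $\Lambda+\sum_k\Delta_kV_kc_{ki}$, which has expectation at most $5\,\mathbb E\Lambda$ by (P3). So their total potential does not increase in expectation.

*An inactive client $j$.* By (P1), $u_j\le1$ and $c_{kj}\le2\ell_{kj}$, the expected increase of $Q_j$ is at most
$$\sum_k(\mathbb E\Delta_k)\,v_{kj}\cdot2\ell_{kj}.$$
This is the expected decrease of $2L_j$.

The factor $d_jK_j/B_j$ does not change, so it remains to consider $u_j/(1+m_j)$. Let $\eta=v_{ij}/d_j$ if $i$ is opened, and $\eta=0$ if nothing is opened. Let
$$\delta=\sum_k\Delta_kv_{kj}/d_j\in[0,m_j]$$
be the decrease of $m_j$. By (P1), $\mathbb E\eta=\mathbb E\delta$. Also
$$(1+\delta)(1+m_j-\delta)=1+m_j+\delta(m_j-\delta)\ge1+m_j.$$
Hence the new value of $u_j/(1+m_j)$ is
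$$\frac{u_j(1-\eta)}{1+m_j-\delta}\le\frac{u_j(1-\eta)(1+\delta)}{1+m_j}\le\frac{u_j(1-\eta+\delta)}{1+m_j}.$$
The last expression has expectation $u_j/(1+m_j)$, as required.

### 4.5 Derandomization and bit length

A step has at most $|\mathcal F|+1$ outcomes. Choose one that minimizes $\Phi$, evaluated before any client switches formulas. By Section 4.4, this does not increase $\Phi$.

To keep the numbers short, modify each Case 2 step before executing it: round every $\Delta_k$ with $k\ne i$ down to a multiple of $2^{-N}$. Use the rounded values for both the masses and the reservations, and then determine which clients are active. Equation (5) is still preserved, and the reserved amount in (P2) is still at most $V_i$. So Section 4.3 and the comparison of the two formulas remain valid.

Let $\Gamma$ bound all entries of $o$, $c$ and $\ell$, and let $d=\sum_jd_j$. For inactive clients $K_j/B_j\le2\Gamma$, and always $v_{kj}\le d_j$. So, with the formulas held fixed, the derivative of the new potential with respect to any $\Delta_k$ has absolute value at most $(1+4d)\Gamma$. All roundings together therefore add at most
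$$|\mathcal F|^2(1+4d)\Gamma\,2^{-N}$$
to $\Phi$. This is at most $\varepsilon$ for an $N$ that is polynomial in the input length.

Every positive mass is now $2y_k$ minus a multiple of $2^{-N}$. Every $u_j$ is a product of at most $|\mathcal F|$ numbers of the form $1-v_{ij}/d_j$. Hence all quantities have polynomial bit length. This proves Lemma 4. ∎

## 5. Rounding MFN-LP⁺

The next lemma is the greedy augmentation argument of [7, 11], applied to a point that need not be feasible.

**Lemma 5.** Given a point $(x,y)$ and a set $S_0$ with $\operatorname{asg}(S_0)<\infty$, one can find in polynomial time either a violated inequality (1), or a set $S$ such that for all $\omega\in(0,1]$,
$$\operatorname{cost}(S)\le o(S_0)+\omega\operatorname{asg}(S_0)+(1-\omega)C+F\ln(1/\omega).$$

*Proof.* Start with $S=S_0$, and write $X=\operatorname{asg}(S)-C$. Repeat the following while $X>F$.

Test (1) for $S$, and return it if it is violated. Otherwise $\sum_iy_i\gamma_i(S)\ge X>0$. Since $\sum_iy_io_i=F$, averaging gives a facility $i$ with
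$$\gamma_i(S)>0\qquad\text{and}\qquad o_i\le(F/X)\,\gamma_i(S).$$
Add it to $S$. There are at most $|\mathcal F|$ iterations.

For the analysis, define the concave function
$$\psi(X)=\inf_{0<\omega\le1}\big(\omega X+F\ln(1/\omega)\big).$$
For $X\le F$ we have $\psi(X)=X$. For $X>F$ we have $\psi(X)=F+F\ln(X/F)$, read as 0 if $F=0$, and so $\psi'(X)=F/X$.

By concavity, each iteration lowers $\psi(X)$ by at least $(F/X)\gamma_i(S)\ge o_i$. Thus $o(S)+C+\psi(X)$ never increases. It ends at $\operatorname{cost}(S)$, and it starts at no more than the claimed bound. ∎

**Proposition 6.** Given a point and rational $\omega\in(0,1]$ and $\varepsilon>0$, one can find in polynomial time either a violated inequality valid for MFN-LP⁺, or a set $S$ with
$$\operatorname{cost}(S)\le\big(2+\ln(1/\omega)\big)F+(1+6\omega)C+\varepsilon.$$
For $\omega=31/90$, this is at most $3.067(F+C)+\varepsilon$.

*Proof.* Apply Lemma 3 with $A=\{i:y_i\ge\frac12\}$. Unless it returns an inequality, apply Lemma 4 with $R=A$, and call the resulting set $S_0$.

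By Lemma 3(a), and because $g$ is supported on $A$, the plan satisfies the hypothesis of Lemma 3(d). We also have $o(A)\le2\sum_{i\in A}o_iy_i$ and $\sum h_{ij}\ell_{ij}\le C$. Therefore
$$o(S_0)+\omega\operatorname{asg}(S_0)\le2F+\omega(2C+5C)+\varepsilon.$$
Now apply Lemma 5. For the last statement, $\ln(90/31)<1.066$ and $1+6\cdot31/90<3.067$. ∎

## 6. Rounding MFN-LP alone

**Proposition 7.** Given a point and rational $\varepsilon>0$, one can find in polynomial time either a violated inequality valid for MFN-LP, or a set $S$ with
$$\operatorname{cost}(S)\le4.303\,F+4.3\,C+\varepsilon.$$

*Proof.* Let $T=2.303>\ln10$. Apply Lemma 3 with $A=\{i:y_i\ge1/(2+T)\}$, and suppose it returns $g,h,\ell$. Ignore clients with $d_j=h(j)=0$ and facilities with $y_i=0$. Put
$$\mu_j=\frac1{d_j}\sum_{i\notin A}h_{ij},\qquad G_j=\sum_{i\in A}h_{ij}\ell_{ij},\qquad H_j=\sum_{i\notin A}h_{ij}\ell_{ij}.$$
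By Lemma 3(c), $\sum_j(G_j+H_j)\le C$.

**Sampling.** Open each $i\notin A$ independently with probability
$$q_i=\frac{Ty_i}{1-2y_i}<1.$$
Let $\xi_i$ be the indicator of this event, and let $R=A\cup\{i:\xi_i=1\}$. For $i\notin A$, put
$$b_{ij}=\frac{(1-2y_i)h_{ij}}{y_id_j}.$$
Then $b_{ij}\in[0,1]$ by Lemma 3(b), and $q_ib_{ij}=Th_{ij}/d_j$.

**The plan.** We first send a fraction $1-u_j$ of each client's demand.

If $\mu_j\le\frac12$, put $u_j=0$. For each $k\in A$, send $h_{kj}/(1-\mu_j)\le2h_{kj}$ units to $k$ via $k$. These amounts sum to $d_j$.

If $\mu_j>\frac12$, order the facilities outside $A$ by nondecreasing $\ell_{ij}$, and denote this order by $\prec$. Put
$$\sigma_{ij}=\xi_ib_{ij}\prod_{k\prec i}(1-\xi_kb_{kj}),\qquad u_j=\prod_{k\notin A}(1-\xi_kb_{kj})=1-\sum_{i\notin A}\sigma_{ij}.$$
Send $(2\mu_j-1)d_j\sigma_{ij}$ units directly to each $i\notin A$. For each $k\in A$, send $2(1-u_j)h_{kj}$ units to $k$ via $k$. The total sent is
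$$(1-u_j)d_j\big((2\mu_j-1)+2(1-\mu_j)\big)=(1-u_j)d_j.$$

Send the remaining demand by applying Lemma 4 to $R$ and the matrix $(u_jh_{ij})$, with $\omega=1$. Its hypotheses follow from Lemma 3(b) and (c). Let $S$ be the resulting set.

The two parts together send at most $2h_{kj}$ from $j$ via $k$, so they form a plan for $(h,\ell)$. Its loads are as follows.

- A facility $k\in A$ has load at most $2h(k)\le U_k-g(k)$.
- A sampled facility $i$ has load at most $\sum_jd_jb_{ij}+2h(i)=h(i)/y_i\le U_i$.
- Any other facility $i\in S$ has load at most $U_i$, and facilities outside $S$ have none.

So Lemma 3(d) applies.

**The cost.** Let $W_j$ be the cost of the direct amounts of $j$ in the first part. The first part costs at most $2(1-u_j)G_j+W_j$ for client $j$. Its terms on the right side of (3) total at most $u_j(G_j+5H_j)$. Hence $\operatorname{cost}(S)\le\Psi+\varepsilon$, where
$$\Psi=o(A)+\sum_{i\notin A}o_i\big(\xi_i+2y_i(1-\xi_i)\big)+2C+\sum_j\big(2G_j+W_j+5u_jH_j\big).$$
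Since $q_i+2y_i(1-q_i)=(2+T)y_i$, the opening terms have expectation at most $(2+T)F$.

We claim that $\mathbb E[W_j+5u_jH_j]\le2.3H_j$. If $\mu_j\le\frac12$, the left side is zero. Otherwise write $\mu=\mu_j$ and $\bar u=\mathbb Eu_j$. Independence gives
$$\bar u=\prod_{k\notin A}\Big(1-\frac{Th_{kj}}{d_j}\Big)\le10^{-\mu},\qquad\mathbb E\sigma_{ij}=\frac{Th_{ij}}{d_j}\prod_{k\prec i}\Big(1-\frac{Th_{kj}}{d_j}\Big).$$
Along the order, the last product is nonincreasing and $\ell_{ij}$ is nondecreasing. Chebyshev's sum inequality with weights $h_{ij}$ yields
$$\sum_{i\notin A}\ell_{ij}\,\mathbb E\sigma_{ij}\le(1-\bar u)\frac{H_j}{\mu d_j}.$$
Using $c_{ij}\le2\ell_{ij}$ and $2\mu-1\le\mu^2$, we get $\mathbb EW_j\le2\mu(1-\bar u)H_j$. Therefore
$$\mathbb E[W_j+5u_jH_j]\le\big(2\mu+(5-2\mu)10^{-\mu}\big)H_j.$$
The coefficient is convex in $\mu$ on $[\frac12,1]$. Its values at the endpoints are $1+4/\sqrt{10}<2.3$ and $2.3$, which proves the claim.

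It follows that $\mathbb E\Psi\le(2+T)F+4.3C$.

Finally, $\Psi$ is a sum of polynomially many products, each with at most one affine factor per variable $\xi_i$. Its conditional expectations can thus be computed exactly in polynomial time. Fix the $\xi_i$ one at a time without increasing the conditional expectation, and then apply Lemma 4 as above. ∎

## 7. Proofs of Theorems 1 and 2

We use the following form of the ellipsoid method.

**Fact B** ([10, Chapter 6]). Suppose a rational polyhedron is given by a separation oracle and a bound on the bit length of its defining inequalities. In oracle-polynomial time, one can find a point in it or determine that it is empty.

Scale the instance so that all opening costs and distances are integers, and put $\varepsilon=10^{-4}$. For Theorem 1, use MFN-LP⁺, Proposition 6 and $\alpha=3.067$. For Theorem 2, use MFN-LP, Proposition 7 and $\alpha=4.303$. Let $\mathrm{LP}$ be the optimum of the chosen relaxation.

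Both relaxations are described by inequalities of polynomial bit length, by Fact A and the form of (1). The propositions return only such inequalities.

To test a value $\tau$, run the algorithm of Fact B on the relaxation with the additional constraint $F+C\le\tau$. At each query, first check this constraint and the bounds $0\le x,y\le1$. If they hold, apply the proposition. If it returns an inequality, pass it to the algorithm. If it returns a set $S$, stop.

Until we stop, all answers are correct separation answers. If the algorithm outputs a point of the polyhedron, the proposition must round that point. So each test takes polynomial time, and it either proves $\tau<\mathrm{LP}$ or finds $S$ with $\operatorname{cost}(S)\le\alpha\tau+\varepsilon$.

Bisect the interval $[-1,\operatorname{cost}(\mathcal F)]$. Maintain that its lower end is less than $\mathrm{LP}$, and that a solution of cost at most $\alpha\tau+\varepsilon$ is known for its upper end $\tau$. Initially $S=\mathcal F$ is such a solution. Once the interval has length at most $\varepsilon$, we have a set $S$ with
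$$\operatorname{cost}(S)\le\alpha(\mathrm{LP}+\varepsilon)+\varepsilon\le\alpha\,\mathrm{LP}+0.0006.$$
Since $\operatorname{cost}(S)$ is an integer, it is either 0 or at least 1. In both cases
$$\operatorname{cost}(S)\le\frac{\alpha}{0.9994}\,\mathrm{LP}.$$
Finally, $3.067/0.9994<3.07$ and $4.303/0.9994<4.31$. A minimum-cost flow computation gives an optimal integral assignment to $S$. This proves both theorems. ∎

## References

1. Z. Abrams, A. Meyerson, K. Munagala, S. Plotkin. On the integrality gap of capacitated facility location. Technical report, Carnegie Mellon University, 2002.
2. A. Aggarwal, A. Louis, M. Bansal, N. Garg, N. Gupta, S. Gupta, S. Jain. A 3-approximation algorithm for the facility location problem with uniform capacities. *Mathematical Programming* 141, 2013.
3. H.-C. An, M. Singh, O. Svensson. LP-based algorithms for capacitated facility location. FOCS 2014; arXiv:1407.3263.
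4. M. Bansal, N. Garg, N. Gupta. A 5-approximation for capacitated facility location. ESA 2012.
5. J. Byrka, Y. Guo, Y. Hu, S. Li, C. Wan, Z. Wang. $k$-Clustering via iterative randomized rounding. arXiv:2604.06046, 2026.
6. R. Carr, L. Fleischer, V. Leung, C. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. SODA 2000.
7. M. Charikar, S. Guha. Improved combinatorial algorithms for facility location problems. *SIAM Journal on Computing* 34, 2005.
8. Z. Friggstad, P. Wu. Multiple swap local search approximations for uniform-cost capacitated facility location with extensions to outliers. arXiv:2610.41187, 2026.
9. R. Gandhi, S. Khuller, S. Parthasarathy, A. Srinivasan. Dependent rounding and its applications to approximation algorithms. *Journal of the ACM* 53, 2006.
10. M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.
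11. S. Guha, S. Khuller. Greedy strikes back: improved facility location algorithms. *Journal of Algorithms* 31, 1999.
12. M.-J. Kao. Improved LP-based approximation algorithms for facility location with hard capacities. arXiv:2102.06613, 2021.
13. G. Nemhauser, L. Wolsey. Maximizing submodular set functions: formulations and analysis of algorithms. *Annals of Discrete Mathematics* 11, 1981.
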